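# Semi-ampleness of the moduli part of Calabi–Yau fibrations in characteristic $p>0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hodge bundle of a locally stable family of log Calabi–Yau pairs over a normal variety of characteristic $p>0$ is semi-ample, provided that the fibers are $F$-pure or have log resolutions. The proviso is automatic in relative dimension at most three. We also prove the b-semi-ampleness conjecture of Prokhorov and Shokurov in characteristic $p$ for fibrations with a semistable model, and show that a base change is necessary. As applications, we obtain a canonical bundle formula with effective boundary, and the characteristic $p$ case of a conjecture of Fujino and Gongyo.

## 1. Introduction

### 1.1. Historical motivation

Let $f:(X,\Delta)\to T$ be a fibration with $K_X+\Delta\sim_{\mathbb Q}f^*D$. The canonical bundle formula is the decomposition
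$$D\sim_{\mathbb Q}K_T+B_T+M_T, \tag{1.1}$$
where the discriminant $B_T$ measures the singularities of the fibers and the moduli part $M_T$ measures their variation. Over $\mathbb C$, the moduli part is nef on a high enough model of $T$ [Kaw98, Amb04]. Prokhorov and Shokurov conjectured that it is semi-ample there [PS09, Conj. 7.13]. This was proved by Bakker, Filipazzi, Mauri and Tsimerman [BFMT25], and again by Hu, Liu and Shen [HLS26]. Both proofs identify $M_T$, after an alteration, with the Hodge bundle of a variation of Hodge structure.

This article treats the same question in characteristic $p>0$, where there is no period map. The Hasse invariant is a natural section of a power of the Hodge bundle, but it vanishes at every non-ordinary fiber. We construct further sections, which do not vanish at such fibers.

### 1.2. List of the results

The base field $k$ is algebraically closed of characteristic $p>0$. No result restricts $p$, the dimension of the base, or the Cartier index.

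- The Hodge bundle of a locally stable family is semi-ample if its fibers are $F$-pure or have log resolutions (Theorem 1.1).
- The b-semi-ampleness conjecture holds after semistable reduction (Theorem 1.2). Without a base change, even b-nefness fails (Example 9.2).
- With no assumption on the special fibers, the moduli part is effective (Theorem 1.3).
- Semi-ampleness of $-K$ descends along smooth morphisms (Theorem 1.4).

### 1.3. Statement for families

A family $f:(X,\Delta)\to T$ is *locally stable* if $f$ is flat, $K_{X/T}+\Delta$ is $\mathbb Q$-Cartier, and the fibers are semi-log canonical.

**Theorem 1.1** (Semi-ampleness of the Hodge bundle, special case of Theorem 7.2). *Let $f:(X,\Delta)\to T$ be a projective locally stable family over a normal variety, with normal and connected geometric generic fiber, such that $K_{X/T}+\Delta\sim_{\mathbb Q}f^*M$. Assume that the normalization of every closed fiber, with its induced boundary, is sharply $F$-pure or has a log resolution. Then $M$ is semi-ample.*

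The assumption on the closed fibers always holds in relative dimension at most three [CP08, Cut09]. In any dimension, it holds for normal crossing fibers.

### 1.4. Statements for fibrations

By a *log Calabi–Yau fibration* we mean a projective surjective morphism $f:X\to T$ of normal varieties with normal and connected geometric generic fiber, together with a $\mathbb Q$-divisor $\Delta$ that is effective on the generic fiber and satisfies $K_X+\Delta\sim_{\mathbb Q}f^*D$ for a $\mathbb Q$-Cartier $D$.

**Theorem 1.2** (b-semi-ampleness, special case of Theorem 7.4). *Consider a log Calabi–Yau fibration with log canonical geometric generic fiber. Suppose that it has a semistable model over an alteration $S\to T$. Then $M_S$ is semi-ample, and $M_{S'}$ is the pullback of $M_S$ for every dominant morphism $S'\to S$ from a normal variety.*

**Theorem 1.3** (Effective canonical bundle formula). *Consider a log Calabi–Yau fibration with $\Delta\ge0$. Suppose that its geometric generic fiber is sharply $F$-pure, or is log canonical and has a log resolution. Then $M_T$ is $\mathbb Q$-linearly equivalent to an effective $\mathbb R$-divisor, and there is a $\mathbb Q$-divisor $\Delta_T\ge B_T\ge0$ with*
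$$K_X+\Delta\sim_{\mathbb Q}f^*(K_T+\Delta_T).$$

**Theorem 1.4** (The Fujino–Gongyo conjecture in characteristic $p$). *Let $f:X\to T$ be a smooth surjective morphism of smooth projective varieties. If $-K_X$ is semi-ample, then so is $-K_T$.*

**Remark 1.5.** Semistable models always exist in characteristic zero [ALT18], but their existence is open in characteristic $p$, and we do not prove it. Thus, for an arbitrary fibration, Theorem 1.2 only reduces b-semi-ampleness to semistable reduction. Theorems 1.1, 1.3 and 1.4 assume neither semistable reduction nor the minimal model program.

**Remark 1.6** (Earlier work in characteristic $p$).

1. Relative dimension one can be treated through moduli of curves [CTX15, Wit21]. The formula of Theorem 1.3 can fail if the geometric generic fiber is not log canonical [Wit21, Ex. 3.5].
2. For $F$-pure fibers and index prime to $p$, Frobenius traces give nefness [Pat14] and pseudo-effectivity [Eji19].
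3. Das and Schwede proved an effective formula when the generic fiber is globally $F$-split [DS17].
4. Benozzo proved nefness over curves for $p>2$, assuming the minimal model program, inversion of adjunction and log resolutions, and hence unconditionally for threefolds with $p>5$ [Ben23].
5. Over $\mathbb C$, Theorem 1.4 was conjectured in [FG12, Conj. 1.3] and proved by Birkar and Chen [BC16]. Ejiri proved the nef, Fano and weak Fano versions in characteristic $p$, and left the semi-ample one open [Eji19].

### 1.5. Outline of the proof

**1.5.1. The tensor.** Let $\omega$ be a pluricanonical form trivializing a multiple of $K+\Delta$ on the generic fiber. From the Cartier operator and $\omega$ we build a multi-semilinear operation $\Theta$ on a finite-dimensional space $W$ of rational top forms. Scalars in $\mathrm{GL}(W)$ act trivially on $\Theta$, while rescaling $\omega$ rescales $\Theta$. So the $\mathrm{GL}(W)$-invariants of $\Theta$ are rational sections of multiples of $M_T$.

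**1.5.2. Regularity.** The Cartier operator respects logarithmic orders of forms. This shows that the invariants have no poles (Section 5). The logarithmic orders are the weight functions of [MN15]; see also [Tem16], and [Can20] for log discrepancies via Frobenius.

**1.5.3. Non-vanishing.** On a mildly singular fiber we find a subspace $W'$ that is spanned by the values of $\Theta$ on $W'$ (Section 3). By the Hilbert–Mumford criterion, this makes $\Theta$ semistable (Section 4). Hence some invariant does not vanish at that fiber (Section 6). For hypersurfaces, the principle that log canonicity implies GIT semistability of the equation is known [Hac04, Oka11]. Here $\Theta$ plays the role of the equation.

## 2. General preliminaries

### 2.1. Basic notation

Varieties are integral. A $\mathbb Q$-divisor is *semi-ample* if a positive multiple is Cartier and globally generated. We always write $q=p^e$ with $e>0$.

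For a function field $L$ of dimension $n$ over a perfect field $\kappa$, put $\Omega_L=\Omega^n_{L/\kappa}$. This is a line over $L$. We write tensor products of its elements, and their inverses, multiplicatively.

### 2.2. The Cartier operator

Let $t=(t_1,\dots,t_n)$ be a separating transcendence basis, and put $d\log t=\bigwedge_i dt_i/t_i$. The Cartier operator on $\Omega_L$ is
$$C\Big(\sum_{a\in\{0,\dots,p-1\}^n} g_a^p\,t^a\,d\log t\Big)=g_0\,d\log t .$$
It is independent of $t$ [BK05, §1.3]. The following properties are read off from this formula.

- **(C1)** $C$ is additive, $C(g^p\eta)=gC(\eta)$, and $C$ commutes with extensions of the perfect ground field.
- **(C2)** For a prime divisor $E$ on a normal model of $L$, we have $\operatorname{ord}_E(C\eta)+1\ge(\operatorname{ord}_E\eta+1)/p$.
- **(C3)** Let $A$ be a perfect valuation ring of $\kappa$, and let $B\subset L$ be a local ring of a smooth $A$-model at a point of the closed fiber. Then $C$ preserves $\Omega^n_{B/A}$ and commutes with reduction modulo $\mathfrak m_A$. Indeed, for étale coordinates $t$, the $t^a$ form a basis of $B$ over $B^p$.

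### 2.3. Birationally $F$-pure forms

A non-zero $\theta\in\Omega_L^{q-1}$ defines a $p^{-e}$-linear map $\sigma_\theta:L\to L$ by
$$\sigma_\theta(g)=C^e(g\eta^q/\theta)/\eta,$$
independently of $0\ne\eta\in\Omega_L$. Every non-zero $p^{-e}$-linear map arises this way. On a normal variety, $\sigma_\theta$ sends $\mathcal O(G)$ to $\mathcal O$ exactly when $\operatorname{div}\theta+G\le0$ [BK05, §1.3].

We call $\theta$ a *splitting form of level $q$* if $\sigma_\theta(1)=1$, that is, if
$$C^e(\eta^q/\theta)=\eta\qquad\text{for all }\eta\in\Omega_L. \tag{2.1}$$
An example is $(d\log t)^{q-1}$. Iterating (2.1) shows that $\theta^{(q^j-1)/(q-1)}$ is a splitting form of level $q^j$.

**Definition 2.1.** A non-zero $\omega\in\Omega_L^m$ is *birationally $F$-pure* if there are splitting forms $\theta_1,\dots,\theta_s$ of a common level $q$ such that every valuation ring of $L/\kappa$ contains one of the functions $\omega^{q-1}/\theta_i^m$.

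By iteration, $q$ may be replaced by any of its powers. In particular, we may assume that $m$ divides $q(q-1)$.

**Lemma 2.2.** *Let $Z$ be a normal proper model of $L$ over an algebraically closed $\kappa$, and put $\Delta_Z=-\frac1m\operatorname{div}\omega$. If $(Z,\Delta_Z)$ is sharply $F$-pure, or is log canonical and has a log resolution, then $\omega$ is birationally $F$-pure.*

*Proof.* Every valuation ring has a center on every proper model. So it suffices to cover one such model by finitely many open sets, on each of which some $\omega^{q-1}/\theta^m$ is regular. Iteration then gives a common level.

In the first case, $\mathcal O\to F^e_*\mathcal O(\lceil(q-1)\Delta_Z\rceil)$ splits locally. The associated splitting form satisfies $\operatorname{div}\theta\le-(q-1)\Delta_Z$, which is the required regularity.

In the second case, $\operatorname{div}\omega$ on the log resolution has simple normal crossing support and coefficients at least $-m$. For adapted local coordinates $t$, the function $\omega/(d\log t)^m$ is regular. Take $\theta=(d\log t)^{p-1}$. ∎

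### 2.4. The moduli divisor

**Setting 2.3.** Let $T$ be a normal variety of dimension $d\geq1$ with function field $K$. Let $Y$ be a proper, geometrically normal and geometrically integral $K$-variety of dimension $n$, with function field $F$. Let $0\ne\omega\in(\Omega^n_{F/K})^m$ satisfy $\operatorname{div}_Y\omega\le0$.

Setting 2.3 is preserved by base change along any dominant morphism $T'\to T$ from a normal variety. We use the isomorphism $\Omega^n_{F/K}\otimes_K\Omega^d_{K/k}\cong\Omega^{n+d}_{F/k}$ given by the wedge product.

Let $\Gamma\subset T$ be a prime divisor, and let $\alpha$ generate $\omega_T(\Gamma)$ at its generic point. A *divisor over $\Gamma$* is a prime divisor $E$ on a normal $k$-variety with function field $F$, such that $\operatorname{ord}_E|_K=b_E\operatorname{ord}_\Gamma$ with $b_E>0$. Define
$$\operatorname{wt}_E(\omega)=\frac1{b_E}\Big(\frac{\operatorname{ord}_E(\omega\wedge\alpha^m)}m+1\Big),\qquad M_T(\omega)=\sum_\Gamma\Big(\inf_{E\text{ over }\Gamma}\operatorname{wt}_E(\omega)\Big)\Gamma .$$
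For now, $M_T(\omega)$ is a formal sum with coefficients in $\mathbb R\cup\{-\infty\}$. For $c\in K^\times$ we have
$$M_T(c\,\omega)=M_T(\omega)+\tfrac1m\operatorname{div}c. \tag{2.2}$$

This is the moduli part in (1.1). Indeed, given a log Calabi–Yau fibration, write $K_T=\operatorname{div}\alpha_T$ and choose $m$ and $\omega$ with
$$\operatorname{div}(\omega\wedge\alpha_T^m)+m\Delta=f^*(mD).$$
The generic fiber and $\omega$ are as in Setting 2.3. The log discrepancy of a divisor $E$ over $\Gamma$ is
$$A_{X,\Delta}(E)=1+\tfrac1m\operatorname{ord}_E(\omega\wedge\alpha_T^m)-b_E\operatorname{coeff}_\Gamma D=b_E\big(\operatorname{wt}_E(\omega)+1+\operatorname{coeff}_\Gamma(K_T-D)\big).$$
The coefficient of $\Gamma$ in $B_T$ is $1-\inf_E A_{X,\Delta}(E)/b_E$, that is, one minus the log canonical threshold of $f^*\Gamma$. Hence
$$D=K_T+B_T+M_T(\omega). \tag{2.3}$$
If $\Delta\ge0$, then taking for $E$ a component of $f^{-1}(\Gamma)$ dominating $\Gamma$ gives $B_T\ge0$.

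**Lemma 2.4.** *In Setting 2.3, let $h:U\to T$ be a smooth morphism from a variety with function field $F$, such that $\omega$ generates $(\Omega^n_{U/T})^m$. Then $M_{T'}(\omega)\le0$ over $h(U)$, for every dominant $T'\to T$.*

*Proof.* Let $\Gamma\subset T'$ be a prime divisor whose image meets $h(U)$, and let $E$ be a component of its preimage in $U\times_TT'$. Then $b_E=1$, and $\omega\wedge\alpha^m$ has a pole of order $m$ along $E$. So $\operatorname{wt}_E(\omega)=0$. ∎

## 3. The Cartier tensor

**Setting 3.1.** Let $L/\kappa$ be a function field over a perfect field, and let $0\neq\omega\in\Omega_L^m$. Choose $q=p^e$ such that $m$ divides $N:=q(q-1)$. For $\eta_0,\dots,\eta_N\in\Omega_L$, put
$$\Theta(\eta_0;\eta_1,\dots,\eta_N)=C^e\Big(\eta_0\cdot\frac{C^e(\eta_1)\cdots C^e(\eta_N)}{\omega^{N/m}}\Big)\in\Omega_L .$$

The fraction is an element of $L$. The map $\Theta$ is additive in each argument. A scalar $c\in\kappa$ comes out of the first argument as $c^{1/q}$, and out of any other argument as $c^{1/q^2}$.

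We call a non-zero finite-dimensional $\kappa$-subspace $W'\subset\Omega_L$ *self-generating* if it lies in the span of $\Theta(W';W',\dots,W')$. This property is preserved by extensions of the perfect ground field.

**Proposition 3.2.** *If $\omega$ is birationally $F$-pure, then for a suitable $q$ there is a self-generating subspace.*

*Proof.* Take $q$ and $\theta_1,\dots,\theta_s$ as in Definition 2.1, with $m\mid N$. Put
$$y_i=\theta_i^{\,q}/\omega^{N/m}\in L^\times .$$
Then $y_i^{-m}=(\omega^{q-1}/\theta_i^m)^q$. So every valuation ring of $L/\kappa$ contains some $y_i^{-1}$.

The $y_i$ generate the unit ideal of $\kappa[y_1,\dots,y_s]$. Otherwise they would all lie in the maximal ideal of some valuation ring. Hence, for some $\ell$, there is a relation
$$1=\sum_{0<|a|\le\ell}c_a\,y^a,\qquad c_a\in\kappa . \tag{3.1}$$
Fix $0\ne\eta_*\in\Omega_L$, and let $W'$ be the span of the forms
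$$\xi_{a,i}=(y^a\eta_*)^q/\theta_i,\qquad |a|\le\ell,\quad a_i>0 .$$
By (2.1), $C^e(\xi_{a,i})=y^a\eta_*$. The image $C^e(W')$ is a $\kappa$-subspace, so by (3.1) it also contains $\eta_*$. Thus it contains $y^a\eta_*$ for all $|a|\le\ell$.

Fix $\xi=\xi_{a,i}$ and put $\eta=y^a\eta_*$. Since $a_i>0$, there is $\xi'\in W'$ with $C^e(\xi')=\eta/y_i$. Using the definition of $y_i$, then $q+N=q^2$, and then (2.1), we get
$$\Theta(\xi;\xi',\xi,\dots,\xi)=C^e\Big(\frac{\eta^q}{\theta_i}\cdot\frac{\eta^N}{\theta_i^{\,q}}\Big)=C^e\Big(\frac{\xi^q}{\theta_i}\Big)=\xi .$$
So every generator of $W'$ is a value of $\Theta$ on $W'$. ∎

## 4. Semistability

In Setting 3.1, let $W\subset\Omega_L$ be a $\kappa$-subspace of dimension $r$ that is stable under $\Theta$. For a basis $e_1,\dots,e_r$ and an index $J=(j_0,\dots,j_N)$, write
$$\Theta(e_{j_0};e_{j_1},\dots,e_{j_N})=\sum_l c_J^l\,e_l,\qquad x_J^l:=(c_J^l)^{q^2}.$$
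Under a change of basis, the vector $x=(x_J^l)$ transforms according to the representation
$$V^{(q^2)}\otimes(V^{(q)})^*\otimes(V^*)^{\otimes N}$$
of $\mathrm{GL}_r$. Here $V$ is the standard representation, and the superscripts in parentheses denote Frobenius twists. This representation is algebraic and defined over $\mathbb F_p$. The torus element $\operatorname{diag}(z^{a_1},\dots,z^{a_r})$ multiplies $x_J^l$ by $z^{\langle a;J,l\rangle}$, where
$$\langle a;J,l\rangle:=q^2a_l-q\,a_{j_0}-a_{j_1}-\dots-a_{j_N}. \tag{4.1}$$

By an *invariant* we mean a homogeneous $\mathrm{GL}_r$-invariant polynomial $P\in\mathbb F_p[x_J^l]$ of positive degree. The value $P(x)$ does not depend on the basis.

**Proposition 4.1.** *If $W$ contains a self-generating subspace $W'$, then $P(x)\ne0$ for some invariant $P$.*

*Proof.* We extend $\Theta|_W$ semilinearly to $W\otimes\bar\kappa$, and so assume that $\kappa$ is algebraically closed. Formation of the invariant ring commutes with field extensions.

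Suppose that all invariants vanish at $x$. By the Hilbert–Mumford criterion, which holds in every characteristic [MFK94, Thm 2.1 and Appendix to Ch. 1], some one-parameter subgroup takes $x$ to $0$. That is, there are a basis and integers $a_1,\dots,a_r$ such that $\langle a;J,l\rangle>0$ whenever $c_J^l\ne0$.

Let $W^{\ge c}$ be the span of the $e_j$ with $a_j\ge c$. Since $q+N=q^2$, formula (4.1) shows that
$$\Theta(W^{\ge c};W^{\ge c},\dots,W^{\ge c})\subset W^{\ge c+1}$$
for every integer $c$. Take the largest $c$ with $W'\subset W^{\ge c}$. As $W'$ is self-generating, $W'\subset W^{\ge c+1}$. This is a contradiction. ∎

## 5. A lower bound for the moduli divisor

**Setting 5.1.** In Setting 2.3, fix $q$ with $m\mid N=q(q-1)$ and an effective Weil divisor $H$ on $Y$. Put
$$W=H^0(Y,\omega_Y(qH))\subset\Omega^n_{F/K}.$$
Let $\mathbb K$ be the perfect closure of $K$. We form $C$ and $\Theta$ for the function field $F\otimes_K\mathbb K$ over $\mathbb K$.

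**Lemma 5.2.** *The space $W_{\mathbb K}=W\otimes_K\mathbb K$ is stable under $\Theta$.*

*Proof.* As $Y$ is geometrically normal, $W_{\mathbb K}$ consists of the forms on $Y_{\mathbb K}$ with divisor at least $-qH$. By (C2), $C^e$ sends these to forms with divisor at least $-H$. Since $\operatorname{div}\omega\le0$, the argument of the outer $C^e$ in $\Theta$ has divisor at least $-qH-NH=-q^2H$. Now apply (C2) again. ∎

So every invariant $P$ gives an element $P(x)\in\mathbb K$. It is unchanged when $K$ is extended.

**Proposition 5.3.** *Let $P$ be an invariant of degree $\delta$ with $P(x)\neq0$. Write $g=P(x)^{p^s}$ with $s$ so large that $g\in K$, and put $a=p^s\delta qN$. Then, for every dominant $T'\to T$ from a normal variety,*
$$M_{T'}(\omega)+\tfrac1a\operatorname{div}_{T'}g\ge0 .$$

*Proof.* We may assume that $T'=T$. Fix a prime divisor $\Gamma$ and a divisor $E$ over it. Put $v=\operatorname{ord}_E/b_E$. This valuation restricts to $\operatorname{ord}_\Gamma$ on $K$, and we also write $v$ for the unique extension of $\operatorname{ord}_\Gamma$ to $\mathbb K$. We have to show that
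$$v(P(x))\ge-\delta qN\operatorname{wt}_E(\omega). \tag{5.1}$$
Let $u_1$ be a uniformizer at $\Gamma$, and let $u_2,\dots,u_d$ lift a separating transcendence basis of $k(\Gamma)$. Take $\alpha=d\log u$, so that $C\alpha=\alpha$. For $\xi\in(\Omega^n_{F/K})^i$, put
$$w(\xi)=\frac{\operatorname{ord}_E(\xi\wedge\alpha^i)+i}{b_E}.$$
Then $w$ is additive on products, it equals $v$ for $i=0$, and $w(\omega)=m\operatorname{wt}_E(\omega)$.

*Step 1: orthogonal bases.* Call linearly independent forms $e_l$ *orthogonal* if
$$w\Big(\sum a_le_l\Big)=\min_l\big(v(a_l)+w(e_l)\big)\quad\text{for all }a_l\in K .$$
We claim that an orthogonal family in a finite-dimensional $K$-subspace extends to an orthogonal basis of that subspace.

Let $A=\mathcal O_{T,\Gamma}$, with completion $\widehat A$ and complete fraction field $\widehat K$. The ring $R=\mathcal O_E\otimes_A\widehat A$ is Noetherian. It is contained in $F\otimes_K\widehat K$, which is a domain because $Y$ is geometrically integral. If $y$ is a uniformizer of $\mathcal O_E$, then $R/yR=k(E)$. Hence $R_{(y)}$ is a discrete valuation ring, and $v$ extends to a valuation on $F\otimes_K\widehat K$.

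So $w$ extends to a norm after tensoring our subspace with $\widehat K$. Over a complete discretely valued field the claim is standard [BGR84, §2.4]. Orthogonality is preserved by small perturbations, so the new basis vectors can be chosen over $K$.

*Step 2: extension to $\mathbb K$.* For $\xi\in(\Omega^n_{F/K})^i\otimes_K\mathbb K$, define $w(\xi)$ as the supremum of $\min_j(v(c_j)+w(\xi_j))$ over all expressions $\xi=\sum c_j\xi_j$ with $c_j\in\mathbb K$ and $\xi_j\in(\Omega^n_{F/K})^i$. This function is ultrametric, and
$$w(\xi\xi')\ge w(\xi)+w(\xi'),\qquad w(\xi/\omega)=w(\xi)-w(\omega). \tag{5.2}$$
For an orthogonal family and $c_l\in\mathbb K$, we have
$$w\Big(\sum c_le_l\Big)=\min_l\big(v(c_l)+w(e_l)\big). \tag{5.3}$$
Indeed, given any other expression, extend the $e_l$ to an orthogonal basis of a space containing all its forms, and expand in that basis.

*Step 3: we claim that $w(C\eta)\ge w(\eta)/p$.* By semilinearity, we may assume that $\eta\in\Omega^n_{F/K}$. Then $C\eta=\sum c_le_l$ with $c_l\in K^{1/p}$ and $e_l\in\Omega^n_{F/K}$, and we may choose the $e_l$ orthogonal. For $\beta\in\Omega^d_{K/k}$, the Cartier operators of $F/k$ and $K/k$ satisfy
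$$C(\eta\wedge\beta)=\sum_l e_l\wedge C(c_l^p\beta). \tag{5.4}$$
To see this, note that the right side depends only on the tensor $\sum c_l\otimes e_l$, and does so additively. So it suffices to take $\eta=b\,h^p\,t^i\,d\log t$, where $b\in K$, $h\in F$, $t$ is a separating transcendence basis of $F/K$, and $i\in\{0,\dots,p-1\}^n$. Both sides vanish if $i\ne0$. If $i=0$, both equal $h\,d\log t\wedge C(b\beta)$.

For $c_j\ne0$, take $\beta=c_j^{-p}\alpha$. The right side of (5.4) becomes $(\sum a_le_l)\wedge\alpha$ with $a_l\in K$ and $a_j=1$. By orthogonality, and by (C2) for $F/k$,
$$w(e_j)\ \ge\ w\Big(\sum a_le_l\Big)\ \ge\ \frac{w(\eta)-p\,v(c_j)}p .$$
Together with (5.3), this proves the claim.

*Step 4: conclusion.* Choose an orthogonal basis $e_l$ of $W$, and put $w_l=w(e_l)$. By Step 3 and (5.2),
$$w\big(\Theta(e_{j_0};e_{j_1},\dots,e_{j_N})\big)\ge\frac1q\Big(w_{j_0}+\frac1q\sum_{i\ge1}w_{j_i}-N\operatorname{wt}_E(\omega)\Big).$$
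Multiplying by $q^2$ and using (5.3), we obtain
$$v(x_J^l)\ge-\langle(w_1,\dots,w_r);J,l\rangle-qN\operatorname{wt}_E(\omega). \tag{5.5}$$
The polynomial $P$ is invariant under the diagonal torus. So the linear forms (4.1) attached to the $\delta$ factors of any monomial of $P$ add up to zero. Summing (5.5) over these factors gives (5.1). ∎

## 6. Non-vanishing

**Definition 6.1.** In Setting 2.3, a *good chart* for $\omega$ at a closed point $t\in T$ consists of a morphism $h:U\to T$ as in Lemma 2.4 and an irreducible component $Z$ of $U_t$ such that $\omega|_Z$ is birationally $F$-pure.

**Proposition 6.2.** *Suppose that $\omega$ has a good chart at $t$. Then there are an integer $a>0$ and a function $g\in K^\times$, which is a unit at $t$, such that*
$$M_{T'}(\omega)+\tfrac1a\operatorname{div}_{T'}g\ge0$$
*for every dominant $T'\to T$ from a normal variety. Moreover, $M_{T'}(\omega)=0$ over a neighborhood of $t$ that is independent of $T'$.*

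*Proof.* By Proposition 3.2, for a suitable $q$ there is a self-generating subspace $W'\subset\Omega^n_{k(Z)/k}$ for $\omega|_Z$. Lift a basis of $W'$ to the stalk of $\Omega^n_{U/T}$ at the generic point of $Z$. The lifts are finitely many rational forms on $Y$. Choose $H$ so large that they lie in the space $W$ of Setting 5.1.

Let $\Gamma$ be a prime divisor on a normal birational model $T_1\to T$ that maps to $t$. Then $E=Z\times\Gamma$ is a prime divisor on $U\times_TT_1$, with $b_E=1$ and $\operatorname{wt}_E(\omega)=0$. Let $A$ and $B$ be the local rings of $\Gamma$ and $E$. The function $w$ of Section 5 is the order with respect to the lattice $\Omega^n_{B/A}$. In particular, its values are integers.

By Step 1 above, $W$ has an orthogonal basis $e_l$, and we normalize it so that $w(e_l)=0$. The reductions $\bar e_l$ along $E$ are linearly independent over $k(\Gamma)$, and hence over its perfect closure $\kappa$. Let $\overline W$ be their $\kappa$-span in the space of top forms on $Z_\kappa$. Our lifts have $w\ge0$, so they lie in $\bigoplus Ae_l$. Therefore
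$$W'\otimes_k\kappa\subset\overline W .$$

By (5.5), the coordinates $x_J^l$ in this basis lie in the perfection $A_\infty$ of $A$. The ring $B\otimes_AA_\infty$ is a local ring of a smooth $A_\infty$-scheme, and its residue field is the function field of $Z_\kappa$. As $\omega$ is a generator there, (C3) shows that $\Theta$ commutes with reduction. So $\overline W$ is stable under the operation $\Theta$ of $\omega|_Z$, and the coordinate vector of that operation is the reduction of $x$.

By Proposition 4.1, some invariant $P$ does not vanish at this reduction. That is, $P(x)$ is a unit of $A_\infty$. Let $g$ and $a$ be as in Proposition 5.3, which gives the asserted inequality.

On $h(U)$, Lemma 2.4 gives $M_T(\omega)\le0$, and so $\operatorname{div}g\ge0$ there. Hence $g$ is regular at $t$. It is a unit in $A$, which dominates $\mathcal O_{T,t}$, so it is a unit at $t$. Finally, over the open subset of $h(U)$ where $g$ is a unit, we have both $M_{T'}(\omega)\ge0$ and $M_{T'}(\omega)\le0$. ∎

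## 7. Semi-ampleness of the moduli divisor

**Theorem 7.1** (Main theorem, general version). *In Setting 2.3, suppose that for every closed point $t\in T$ there is $c\in K^\times$ such that $\omega/c$ has a good chart at $t$. Then $mM_T(\omega)$ is a Cartier divisor, with local equation $c$ at $t$, and $M_T(\omega)$ is semi-ample. Moreover,*
$$M_{T'}(\omega)=\tau^*M_T(\omega)$$
*for every dominant morphism $\tau:T'\to T$ from a normal variety.*

*Proof.* By Proposition 6.2 and (2.2), $M_{T'}(\omega)=\frac1m\operatorname{div}_{T'}c$ over a neighborhood of $t$. This gives the Cartier property and the base change formula.

Proposition 6.2 also gives an effective $\mathbb Q$-divisor
$$M_T(\omega/c)+\tfrac1a\operatorname{div}g\ \sim_{\mathbb Q}\ M_T(\omega)$$
whose support misses $t$. As $T$ is Noetherian, finitely many of these divisors have no common point. So a multiple of $M_T(\omega)$ is globally generated. ∎

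### 7.1. Families

Let $f:X\to T$ be a flat projective morphism of normal varieties, with reduced closed fibers and with normal and connected geometric generic fiber. The complement of its smooth locus $X^\circ$ has codimension at least two. Let $\Delta\ge0$ be a $\mathbb Q$-divisor containing no component of a fiber.

Suppose that $K_{X/T}+\Delta\sim_{\mathbb Q}f^*M$. That is, for some $m$ with $mM$ Cartier, there is a rational section $\omega$ of $(\Omega^n_{X^\circ/T})^m$ with
$$\operatorname{div}\omega+m\Delta=f^*(mM).$$
Let $c$ be a local equation of $mM$ at a closed point $t$, and let $Z$ be a component of $X_t$. On the normalization $Z^\nu$, define
$$\Delta_Z=-\tfrac1m\operatorname{div}\big((\omega/c)|_Z\big).$$
If the family is locally stable, then by adjunction $\Delta_Z$ is the conductor plus the transform of $\Delta_t$, and $(Z^\nu,\Delta_Z)$ is log canonical. So the next theorem contains Theorem 1.1.

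**Theorem 7.2.** *Suppose that every closed fiber has a component $Z$ such that $(Z^\nu,\Delta_Z)$ is sharply $F$-pure, or is log canonical and has a log resolution. Then $M$ is semi-ample.*

*Proof.* The generic fiber and $\omega$ are as in Setting 2.3. Let $U$ be the part of $X^\circ\setminus\operatorname{Supp}\Delta$ lying over a small neighborhood of $t$. By Lemma 2.2, $U$ and $Z\cap U$ form a good chart for $\omega/c$ at $t$. By Theorem 7.1, $M=M_T(\omega)$, and this divisor is semi-ample. ∎

### 7.2. Semistable models

**Definition 7.3.** In Setting 2.3, a *semistable model* is a projective morphism $\mathcal X\to T$ of smooth varieties, where $\mathcal X$ has function field $F$, together with simple normal crossing divisors $\partial\mathcal X$ and $\partial T$ satisfying the following conditions.

1. At every closed point of $\mathcal X$ and at its image there are formal coordinates $(z_j)$ and $(s_i)$, adapted to the two divisors, such that $s_i=\prod_{j\in J_i}z_j$ for disjoint non-empty sets $J_i$.
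2. If $\{s_i=0\}\subset\partial T$, then $\{z_j=0\}\subset\partial\mathcal X$ for all $j\in J_i$. Otherwise $J_i=\{j\}$ is a singleton and $\{z_j=0\}\not\subset\partial\mathcal X$.
3. The divisor $G$ of $\omega$, as a section of the line bundle $\Omega^n_{\mathcal X/T}(\log)^{m}$, is supported on $\partial\mathcal X$.

Applying the next theorem with $S$ in place of $T$ gives Theorem 1.2.

**Theorem 7.4.** *In Setting 2.3, suppose that $(Y,-\frac1m\operatorname{div}\omega)$ is geometrically log canonical and that a semistable model exists. Then the conclusions of Theorem 7.1 hold.*

*Proof.* Fix a closed point $t\in T$. Each component $Z$ of $\mathcal X_t$ lies in exactly one component of $\partial\mathcal X$ over each component of $\partial T$ through $t$. Choose $Z$ so that the sum of the coefficients of $G$ along these components is minimal. Let $c$ be the product of local equations of the components of $\partial T$ through $t$, each raised to the corresponding coefficient. Near the generic point of $Z$, the morphism is smooth and $\omega/c$ is a generator.

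By the local form, $Z$ is smooth, and the components of $\partial\mathcal X$ not containing $Z$ cut out a simple normal crossing divisor $\partial Z$. Moreover, $\Omega^n_{\mathcal X/T}(\log)$ restricts to $\omega_Z(\partial Z)$.

Work at a closed point of $Z$. There $Z=\{z_{j(i)}=0\text{ for all }i\}$ for some $j(i)\in J_i$. Let $a_j$ be the coefficient of $\{z_j=0\}$ in $G$. The coefficients of the divisor of $\omega/c$ are as follows.

- For $j\in J_i$, the coefficient is $a_j-a_{j(i)}$. Replacing $j(i)$ by $j$ defines a component of $\mathcal X_t$, so this number is non-negative by the choice of $Z$.
- For $j\notin\bigcup J_i$, the coefficient is $a_j$. If it is non-zero, then $a_j/m$ is the log discrepancy of a divisor over the geometric generic fiber. So it is non-negative.

Thus $(\omega/c)|_Z$ is a regular section of $\omega_Z(\partial Z)^m$ whose divisor is supported on $\partial Z$. By Lemma 2.2, it is birationally $F$-pure. So $\omega/c$ has a good chart at $t$, and Theorem 7.1 applies. ∎

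## 8. Corollaries

### 8.1. The effective canonical bundle formula

*Proof of Theorem 1.3.* Choose $\omega$ as in Section 2.4. By Lemma 2.2 and Proposition 3.2, for a suitable $q$ there is a self-generating subspace of forms on $Y_{\bar K}$. For $H$ large, it lies in $W\otimes_K\bar K$. By Proposition 4.1, $P(x)\ne0$ for some invariant $P$. Proposition 5.3 then gives
$$M_T(\omega)+\tfrac1a\operatorname{div}g\ge0 .$$
By Lemma 2.4, $M_T(\omega)\le0$ on a dense open set. So $M_T(\omega)$ is an $\mathbb R$-divisor with finite support. Put
$$\Delta_T=D-K_T+\tfrac1a\operatorname{div}g .$$
This is a $\mathbb Q$-divisor with $K_T+\Delta_T\sim_{\mathbb Q}D$. By (2.3), $\Delta_T\ge B_T\ge0$. ∎

In particular, if $T$ is a projective curve, then $M_T$ is either $\mathbb Q$-linearly trivial or of positive degree, whatever the special fibers are.

### 8.2. Anti-canonical divisors

The reduction of Theorem 1.4 to a statement on the moduli part follows [FG12, BC16].

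*Proof of Theorem 1.4.* The finite part of the Stein factorization of $f$ is étale. Semi-ampleness descends along finite surjective morphisms of normal varieties, by taking norms. So we may assume that $f$ has connected fibers, of dimension $n>0$.

Fix a closed point $t\in T$ and an integer $b>0$ such that $|-bK_X|$ is base point free. Take general members $D_1,\dots,D_r$ of this system. None of them contains $X_t$, and no $n+1$ of them meet on $X_t$. The multiplicities of the divisors $D_i|_{X_t}$ are bounded independently of $r$. So, for $r\gg0$, the restriction $\Delta_t$ of
$$\Delta=\frac1{br}\sum_iD_i$$
has multiplicity less than $1$ at every point of $X_t$. For $q\gg0$, a local equation of $\lceil(q-1)\Delta_t\rceil$ then has order less than $q$ at every closed point. Hence it does not lie in $\mathfrak m^{[q]}$, and $(X_t,\Delta_t)$ is sharply $F$-pure by Fedder's criterion.

Apply Section 2.4 with $D=0$, choosing $\alpha_T$ to generate $\omega_T$ at $t$. By Lemma 2.2, the complement of $\operatorname{Supp}\Delta$ over a neighborhood of $t$ gives a good chart for $\omega$ at $t$. Take $g$ and $a$ from Proposition 6.2. By (2.3),
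$$-K_T+\tfrac1a\operatorname{div}g=B_T+\Big(M_T(\omega)+\tfrac1a\operatorname{div}g\Big)\ge0 .$$
The left side is a $\mathbb Q$-divisor that vanishes near $t$. As $t$ was arbitrary, $-K_T$ is semi-ample. ∎

### 8.3. The fibers of the Hodge morphism

We use the following theorem of Patakfalvi and Zdanowicz [PZ19, §8]. Let a normal projective pair be fibered over a smooth projective curve, with strongly $F$-regular general fiber and semi-ample relative anti-log canonical divisor. Then all closed fibers are isomorphic as pairs.

**Corollary 8.1.** *In Theorem 1.1, suppose that $T$ is projective and that the closed fibers are strongly $F$-regular. Let $\varphi:T\to\overline T$ be the fibration defined by $M$. If two closed points satisfy $\varphi(s)=\varphi(t)$, then $(X_s,\Delta_s)\cong(X_t,\Delta_t)$.*

*Proof.* The points $s$ and $t$ are joined by a chain of curves contracted by $\varphi$. Pull the family back to the normalization of one such curve. The total space is normal, because the family is flat with normal fibers. Its relative log canonical divisor is the pullback of $M$, and so it is $\mathbb Q$-linearly trivial. The quoted theorem applies. ∎

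## 9. Examples

**Example 9.1** (The Hasse invariant). Let $Y$ be smooth and let $\omega$ generate $\omega_Y$. Take $q=p$ and $H=0$, so that $W=K\omega$. Write $C\omega=h^{1/p}\omega$, where $h$ is the Hasse invariant. The only coordinate of $\Theta$ is
$$x=h^{p+N}=h^{p^2}.$$
So for $H=0$ we recover exactly the powers of the Hasse invariant. The sections that do not vanish at non-ordinary fibers come from $H>0$.

**Example 9.2** (The base change in Theorem 1.2 is necessary). Let $G=\mathbb Z/p$ act on $S=\mathbb P^1\times\mathbb P^1$ by $(y,z)\mapsto(y+1,z+1)$. The only fixed point is $(\infty,\infty)$, and $G$ acts trivially on its tangent space. Let $G$ also act by translations on an ordinary elliptic curve $E_0$. Consider
$$f:X=(E_0\times S)/G\longrightarrow T=S/G .$$
The variety $X$ is smooth, and the geometric generic fiber is a base change of $E_0$. Also $K_X\sim_{\mathbb Q}f^*K_T$, since both sides pull back to $K_{E_0\times S}$. Let $\omega$ be the invariant differential of $E_0$.

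Let $T'\to T$ be a resolution, and let $S'$ be its normalization in $k(S)$. Let $\Gamma'\subset S'$ lie over a prime divisor $\Gamma\subset T'$, with ramification index $b$ and different exponent $\mathfrak d$. As $G$ acts freely on $E_0\times S'$, we may compute weights there. Over the generic point of $\Gamma'$, the pair $(E_0\times S',E_0\times\Gamma')$ is log smooth, and $\omega\wedge\alpha$ has divisor $(\mathfrak d-b)(E_0\times\Gamma')$. Hence
$$\operatorname{coeff}_\Gamma M_{T'}(\omega)=\frac{\mathfrak d-b+1}b .$$
This is zero if the inertia group of $\Gamma'$ is trivial. Otherwise the ramification is wild, and the coefficient is positive.

Divisors on $T$ have trivial inertia. The exceptional curve of the blow-up of $(\infty,\infty)$ is fixed pointwise, so its inertia group is $G$. Therefore, on every sufficiently high resolution, $M_{T'}(\omega)$ is non-zero, effective and exceptional. It has negative self-intersection, and so it is not nef. After the base change $S\to T$, the fibration is birational to a product, and $M_S(\omega)=0$.
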